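# Energy Diffusion and Asymptotic Ergodicity of an Oscillator Coupled to a Chaotic System

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider a harmonic oscillator coupled with strength $\gamma$ to a chaotic system with two degrees of freedom, namely free motion on an arbitrary closed surface of negative curvature. The back reaction is fully included. We prove that on the time scale $\gamma^{-2}$ the oscillator's energy obeys an explicit diffusion equation, with an error $O(\gamma^{2-\varepsilon})$ whose exponent 2 cannot be raised. The diffusion coefficient is positive for every oscillator frequency and every nontrivial coupling function. For smooth ensembles the equation stays valid up to times $\gamma^{-N}$, for any $N$. We then prove that infinite time averages along single trajectories converge in mean square to microcanonical averages as $\gamma\to0$. Finally, we show that in the diffusion limit the mean energy always approaches its equipartition value from below, more slowly than any power of time.

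## 1. Introduction

A chaotic system with few degrees of freedom can damp, and even thermalize, a second system coupled to it. Wilkinson [1] and Berry and Robbins [2] derived the friction force. Jarzynski [3] showed that friction and fluctuations together drive a slow particle toward equilibrium.

Bonança and de Aguiar [4] examined an oscillator coupled to a chaotic system with two degrees of freedom. They calculated the initial energy flow by linear response, using fitted correlation functions. They explained the final state of their simulations by assuming equal *a priori* probabilities. They noted that this assumption is hard to justify, since the coupled system is probably not ergodic, and suggested that it is close to ergodic. Tikhonenkov, Vardi, Anglin and Cohen [5] later proposed a Fokker–Planck equation for energy exchange between small subsystems. Our equation has their form, which they obtained phenomenologically.

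The closest rigorous work is that of Dolgopyat and Liverani [6], based on an averaging theorem of Dolgopyat [7]. They derived energy diffusion for weakly coupled geodesic flows in dimension at least three. Their theorem covers fixed multiples of the time $\gamma^{-2}$ and gives no error estimate. Error estimates are known when the chaotic motion feels no back reaction, as in the work of Liu and Wang [8] and of Canestrari, Liverani and Olla [9].

In this paper we prove both the short time and the long time picture of [4] for a class of chaotic systems, and describe the relaxation between them. A diffusion limit on the scale $\gamma^{-2}$, without a rate, could presumably be extracted from [7] by sampling once per oscillator period. The results that appear to be new are the essentially optimal error in a fully coupled Hamiltonian system, the control of longer and of infinite times, and the slow, one-sided approach to equipartition. The two particular Hamiltonians simulated in [4] are not covered, because the hyperbolicity we need is not available for them.

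Several tools are borrowed. Our loops are a variant of Dolgopyat's standard pairs [7], and our norms are modelled on those of Gouëzel and Liverani [10]. We use the perturbed test function method [11] and one-frequency averaging [12]. The positivity proof adapts arguments of Guillemin and Kazhdan [13] and of Guillarmou, Paternain, Salo and Uhlmann [14].

Section 2 presents the model and the results. Section 3 develops a response theory beyond first order, and Section 4 applies it to the oscillator's energy. Sections 5 and 6 treat short and long times, and Section 7 contains our conclusions.

## 2. The model and main results

Let $M$ be a smooth, closed, connected, oriented surface with curvature $K<0$. Let $f\not\equiv0$ be a smooth real function on $M$ with zero mean. The Hamiltonian is

$$H=E_o+E_c+\gamma zf(q),\qquad E_o=\tfrac12(p_z^2+\omega^2z^2),\qquad E_c=\tfrac12|p|^2,\tag{1}$$

with $(q,p)\in T^*M$ and any fixed $\omega>0$. An oscillator mass $m$ is restored by replacing $\gamma^2$ with $\gamma^2/m$. We call the chaotic system the bath.

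Write $a=(\omega z,p_z)$, $v=|p|$ and $\xi=(q,p/v)$. The point $\xi$ lies in the unit circle bundle $SM$, which carries the geodesic flow $g_t$ and the normalized Liouville measure $d\xi$.

Fix the total energy $H=E_T>0$, and let $\Phi_t$ be the Hamiltonian flow. The microcanonical measure $m_\gamma$ is proportional to $d\xi\,da$ on $\{E_o+\gamma zf<E_T\}$. As $\gamma\to0$, the distribution of $E_o$ under $m_\gamma$ becomes uniform on $[0,E_T]$.

We consider two initial ensembles on this energy surface.

- **Ensemble I**, that of [4]: $z=0$, $p_z=\sqrt{2E_0}$ with $0<E_0<E_T$, and $\xi$ distributed according to $d\xi$.
- **Ensemble II**: $\rho(\xi,a)\,d\xi\,da$, where $\rho$ is a fixed smooth probability density with compact support in $\{E_o<E_T\}$.

The ensemble average of $h$ at time $t$ is $\mu_t(h)$. For a function $\varphi$ of the energy, $\mu_t(\varphi)$ means $\mu_t(\varphi(E_o))$.

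Define

$$\Gamma(t)=\int f\cdot f\circ g_t\,d\xi,\qquad \hat\Gamma(k)=\int_0^\infty\Gamma(t)\cos kt\,dt,\qquad S(E)=\frac{\hat\Gamma(\omega/\sqrt{2E})}{\sqrt{2E}},$$

$$\mathcal A\varphi=(D\varphi')',\qquad D(E)=E\,S(E_T-E),\qquad 0\le E\le E_T.\tag{2}$$

We use three published facts.

**(F1)** The flow $g_t$ mixes exponentially. For each $\theta\in(0,1)$ there are $C,\alpha_0>0$ such that $|\int h_1\cdot h_2\circ g_t\,d\xi|\le Ce^{-\alpha_0|t|}\|h_1\|_{C^\theta}\|h_2\|_{C^\theta}$ whenever $\int h_2\,d\xi=0$ [15].

**(F2)** The stable and unstable directions of $g_t$ are of class $C^{1+\theta}$ for some $\theta>0$ [16].

**(F3)** Let $D\ge0$ be smooth on a compact interval and vanish at its ends. Then $(D\varphi')'$ generates a Markov semigroup that preserves each $C^k$, with norm at most $e^{C_k\tau}$ [17].

By (F1), the even function $\Gamma$ and all its derivatives decay exponentially, so $\hat\Gamma$ is a Schwartz function. Hence $S$ is smooth on $[0,\infty)$ and vanishes to infinite order at $0$. Since $\hat\Gamma\ge0$, (F3) gives a semigroup $P_\tau=e^{\tau\mathcal A}$.

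**Theorem 1 (energy diffusion).**

(a) $S(E)>0$ for all $E>0$.

(b) In ensemble I, for all $\varepsilon,\tau_0>0$ there is a constant $C$ such that, for smooth $\varphi$ and small $\gamma$,

$$\big|\mu_t(\varphi)-(P_{\gamma^2t}\varphi)(E_0)\big|\le C\gamma^{2-\varepsilon}\|\varphi\|_{C^6},\qquad 0\le t\le\tau_0\gamma^{-2}.$$

In general the error is not $o(\gamma^2)$.

**Theorem 2 (thermalization).** Let $\varphi$ be continuous. Then $P_\tau\varphi\to\bar\varphi=E_T^{-1}\int_0^{E_T}\varphi\,dE$ as $\tau\to\infty$, locally uniformly in $(0,E_T)$. In ensemble II, for every $N$,

$$\lim_{\gamma\to0}\ \sup_{0\le t\le\gamma^{-N}}\big|\mu_t(\varphi)-\mu_0(P_{\gamma^2t}\varphi)\big|=0 .$$

**Theorem 3 (asymptotic ergodicity).** Let $h$ be any continuous function on phase space. Put $h_T=T^{-1}\int_0^Th\circ\Phi_t\,dt$, and let $h_\infty$ be its Birkhoff limit. If $\gamma^2T_\gamma\to\infty$, where $T_\gamma=\infty$ is allowed, then

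$$\lim_{\gamma\to0}\int\big|h_{T_\gamma}-m_\gamma(h)\big|^2\,dm_\gamma=0 .$$

**Theorem 4 (slow approach to equipartition).** Let $\mathcal E(\tau)=\lim_{\gamma\to0}\mu_{\tau/\gamma^2}(E_o)$ in ensemble I. Then $\mathcal E(\tau)\to E_T/2$. However, for every $E_0$ and every $\varepsilon>0$,

$$\mathcal E(\tau)\le E_T/2-\tau^{-\varepsilon}\qquad\text{for all sufficiently large }\tau .$$

## 3. Response theory beyond first order

Let $X$ generate $g_t$, let $V$ generate the rotation of the velocity, and put $Y=[V,X]$. Then $[V,Y]=-X$ and $[X,Y]=KV$. Choose $\kappa>0$ with $4\kappa^2\le-K\le1/(4\kappa^2)$. The stable and unstable directions are spanned by $\zeta^{s}=Y+u^sV$ and $\zeta^u=Y+u^uV$, where $u^s<0<u^u$.

In the variables $\xi$ and $w=(v,a)$, the generator of $\Phi_t$ is $L=L_0+\gamma L_1$, where

$$L_0=vX+\omega(a_2\partial_{a_1}-a_1\partial_{a_2}),\qquad L_1=-\frac zv(Yf)V-z(Xf)\partial_v-f\partial_{p_z}.\tag{3}$$

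Let $U_s=e^{sL_0}$ be the uncoupled evolution of observables. Let $\Pi$ be the average over $\xi$, put $Q=1-\Pi$, and let $\bar\Pi$ be the average over both $\xi$ and the oscillator's phase.

Fix $N\ge3$ and $0<\varepsilon\le1/6$, and set

$$\eta=\gamma^\varepsilon,\qquad \Omega=\{v\ge\eta,\ E_o+E_c\le E_T+1\}.$$

Throughout, $\gamma$ is small and constants do not depend on it.

The perturbation (3) is singular at $v=0$. We first show that trajectories stay away from this set.

**Lemma 1.** Every trajectory of either ensemble stays in $\Omega$ for $0\le t\le\gamma^{-N}$.

*Proof.* Consider polynomials in $(p,a,\gamma)$ with coefficients smooth in $q$. Give $p$ weight 1, $\gamma$ weight 2, and $q,a$ weight 0. Let $\mathcal P_j$ consist of the polynomials whose terms all have weight at least $j$. Then $\{\mathcal P_j,\mathcal P_k\}\subset\mathcal P_{j+k-1}$, the bracket with $E_o$ preserves weight, and $H-E_o\in\mathcal P_2$.

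For $j=2,\dots,n$ in turn, let $R_j$ be the part of weight $j$ of the current Hamiltonian. Since the oscillator's flow is periodic, there is a polynomial $\chi_j$ of weight $j$ such that $R_j+\{E_o,\chi_j\}$ is the phase average of $R_j$. The formal Lie series $\exp\{\cdot,\chi_j\}$ replaces $R_j$ by this average and otherwise changes only terms in $\mathcal P_{j+1}$. Each $\chi_j$ can be taken divisible by $\gamma$.

After these steps the Hamiltonian commutes with $E_o$ modulo $\mathcal P_{n+1}$. Transforming $E_o$ back and truncating at weight $n$ gives a polynomial $J$ with

$$J=E_T-\tfrac12v^2+O(\gamma)\ \text{ on the energy surface},\qquad \{J,H\}\in\mathcal P_{n+1}.$$

Thus $\dot J=O(\eta^{n+1})$ while $v\le2\eta$. Passing from $v=2\eta$ to $v=\eta$ changes $J$ by at least $\eta^2$, so it takes a time at least $c\eta^{1-n}$. Initially $v$ is bounded below independently of $\gamma$. Choosing $\varepsilon(n-1)>N$ proves the lemma. ∎

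We next describe the structure that an evolving ensemble retains. Consider a smooth loop $x:S^1\to\Omega$, with normalized measure $d\sigma$ on $S^1$, whose tangent is

$$\partial_\sigma x=y\,(Y+uV+cX+\eta^2\beta\cdot\partial_w),\qquad y>0,\quad \beta\in\mathbb R^3.\tag{4}$$

Put $Z=y^{-1}\partial_\sigma$, $\delta=Z\log y$ and $\mathbf u=(u,c,\beta)$. For any function $F$ on the loop,

$$\int ZF\,d\sigma=\int\delta F\,d\sigma.\tag{5}$$

We call the loop *admissible* if

$$\kappa\le u\le\kappa^{-1},\qquad |(c,\beta)|\le\kappa,\qquad |Z^r\mathbf u|\le B_r\ \ (r\ge1),\qquad |Z^r\delta|\le B'_r\ \ (r\ge0).$$

For a weight $b(\sigma)$ on the loop, let $\|b\|_r=\max_{j\le r}\sup|Z^jb|$. When a loop moves with the flow, we write $\lambda=\partial_t\log y$.

**Lemma 2.** The constants $B_r,B_r'$ can be chosen independent of $\gamma$, and larger than any prescribed values, so that the following holds.

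- The forward flows of $L$ and of $L_0$ preserve admissibility as long as the loop stays in $\Omega$.
- If $\partial_tb=-k\lambda b$ with $k\ge0$, then $\|b_t\|_r\le C_{r,k}\|b_0\|_r$.

*Proof.* A transported vector $\sum T^ie_i$, written in the frame $e_i$ of (4), satisfies $\sum\dot T^ie_i=\sum T^i[e_i,L]$. The commutation relations and $\gamma\le\eta^6$ give

$$\lambda=vu+\eta^2\rho_0,\qquad \dot u=-v(u^2+K)+\eta^2\rho_1,$$

$$\dot c=-vuc+\eta^2\rho_2,\qquad \dot\beta=-vu\beta+\mathcal R\beta+\eta^2\rho_3 .$$

Here $\mathcal R$ is a constant antisymmetric matrix. The $\rho_i$ are polynomials in $\mathbf u$ and $\eta/v$, with smooth coefficients whose derivatives are bounded uniformly in $\gamma$.

Since $v\ge\eta$, the remainders are $o(v)$. Therefore $\dot u>0$ at $u=\kappa$, $\dot u<0$ at $u=1/\kappa$, and $|(c,\beta)|$ decreases when it equals $\kappa$.

For the derivatives we use

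$$[\partial_t,Z]=-\lambda Z,\qquad Zv=\eta^2\beta_v,\qquad Z(\eta/v)=-\eta(\eta/v)^2\beta_v .$$

For $r\ge1$ these give

$$\partial_tZ^ru=-(r+2)vu\,Z^ru+\dots,$$

$$\partial_tZ^r(c,\beta)=-(r+1)vu\,Z^r(c,\beta)-v(c,\beta)Z^ru+(0,\mathcal RZ^r\beta)+\dots$$

The omitted terms are bounded by $C(r+1)\eta^2|Z^r\mathbf u|+C_rv$. Here $C$ is independent of $r$, and $C_r$ depends only on $r$ and $B_1,\dots,B_{r-1}$. Hence, under a smallness condition on $\gamma$ that does not depend on $r$,

$$\partial_t|Z^r\mathbf u|\le-\kappa v|Z^r\mathbf u|+C_r'v .$$

Any $B_r>C'_r/\kappa$ is therefore preserved.

Next, $\dot\delta=-\lambda\delta+Z\lambda$. Thus $\partial_tZ^r\delta=-(r+1)\lambda Z^r\delta+O(v)$, where the remainder involves only the $B_j$ and the earlier $B'_j$. This determines $B'_r$ in the same way.

Finally, $\sup|b|$ does not increase, and $\partial_tZ^rb=-(r+k)\lambda Z^rb+O(v)\|b\|_{r-1}$ for $r\ge1$. Induction on $r$ bounds $\|b_t\|_r$. ∎

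Both ensembles are built from admissible loops. Take the circle of directions over a point $q$ and apply $g_{t_0}$, with $t_0$ fixed and large. By Riccati comparison, the resulting loop has $c=0$ and $\kappa<u<1/\kappa$. Averaging these loops over $q$ gives $d\xi$.

For ensemble I we keep $w$ constant along each loop. For ensemble II we keep $a$ constant, determine $v$ from $H=E_T$, and use $\rho$ as the weight. In this case $\beta=O(\gamma\eta^{-2})$, with all its derivatives. We take $B_r,B_r'$ large enough to include all these loops.

For a smooth function $h$ on $\Omega$, define

$$|h|_r=\sup\Big|\int b\,h(x(\sigma))\,d\sigma\Big|,\qquad \|h\|_{k,r}=\max_{\mathcal D}|\mathcal Dh|_r .$$

The supremum runs over admissible loops and weights with $\|b\|_r\le1$. The maximum runs over products $\mathcal D$ of at most $k$ of the fields $X,Y,V,\partial_v,\partial_{a_1},\partial_{a_2}$.

These norms decrease with $r$ and are bounded by $C\|h\|_{C^k}$. Smooth coefficients can be absorbed into $b$, and $\Pi h(w)$ is an average of loop integrals. Therefore

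$$\|\Pi h\|_{C^k}\le C\|h\|_{k,r},\qquad \|L_1h\|_{k,r}\le C\eta^{-k-1}\|h\|_{k+1,r}.\tag{6}$$

Lemmas 1 and 2 give, for every $r$,

$$|\mu_t(h)|\le C_r|h|_r,\qquad 0\le t\le\gamma^{-N}.\tag{7}$$

Ordinary derivatives of $U_sh$ grow exponentially with $s$, which is the basic obstacle to a perturbation expansion. In the norms above they grow only polynomially.

**Lemma 3.** For $s\ge0$, $\ \|U_sh\|_{k,r+k}\le C(1+s)^{2k}\|h\|_{k,r}$.

*Proof.* The case $k=0$ follows from Lemma 2. We proceed by induction on $k$, and let $W$ denote any of $X,\partial_v,\partial_{a_1},\partial_{a_2}$.

Modulo operators of lower order, a product of $k$ fields either ends with a factor $W$ or equals $Y^iV^{k-i}$. On a loop, the leftmost $Y$ can be replaced by

$$Y=Z-uV-cX-\eta^2\beta\cdot\partial_w,\tag{8}$$

and the $Z$ can then be removed by (5). This lowers $i$ and costs one derivative of the weight in a term of order $k-1$. Induction on $i$ gives

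$$\|h\|_{k,r+1}\le C\Big(|V^kh|_{r+1}+\|h\|_{k-1,r}+\max_W\|Wh\|_{k-1,r}\Big).\tag{9}$$

Now $XU_s=U_sX$ and $\partial_vU_s=U_s(\partial_v+sX)$, while $U_s$ only rotates $\partial_a$. The induction hypothesis therefore gives

$$\|U_sh\|_{k-1,r+k-1}+\max_W\|WU_sh\|_{k-1,r+k-1}\le C(1+s)^{2k-1}\|h\|_{k,r}.\tag{10}$$

It remains to estimate $V^kU_sh$. Let $x_t$ be the uncoupled evolution of an admissible loop, so that $\lambda=vu$, and put $F(t,\sigma)=(V^kU_{s-t}h)(x_t(\sigma))$. We have $[X,V^k]=-kYV^{k-1}$ modulo lower order. By (8),

$$\partial_tF=k\lambda F+I_t .$$

Here $I_t$ consists of the term $-kvZ[(V^{k-1}U_{s-t}h)(x_t)]$, terms containing $V^{k-1}WU_{s-t}h$, and terms of lower order.

Let the weight evolve by $\partial_tb=-k\lambda b$. Then

$$\int b_0F(0)\,d\sigma=\int b_sF(s)\,d\sigma-\int_0^s\!\!\int b_tI_t\,d\sigma\,dt .$$

Suppose $\|b_0\|_{r+k}\le1$. By Lemma 2, the first term on the right is at most $C\|h\|_{k,r}$. By Lemma 2, (5) and (10), the second is at most $C(1+s)^{2k}\|h\|_{k,r}$. Applying (9) to $U_sh$ completes the induction. ∎

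**Lemma 4.** There is $\alpha>0$ such that $|U_sQh|_1\le C(1+s)e^{-\alpha\eta s}\|h\|_{C^1}$.

*Proof.* We begin with the standard thickening argument, as in [6]. Parametrize an admissible loop by $l$, with $dl=y\,d\sigma$. Take an arc $\xi(l)$ of its projection to $SM$, of length at most a small constant $\ell_0$. By (F2) and $u-u^s\ge\kappa$, the map

$$(l,t_1,t_2)\mapsto g_{t_1}\exp(t_2\zeta^s)\,\xi(l)$$

is a $C^{1+\theta}$ chart with uniform bounds.

Let $G$ be a $C^1$ weight supported in the arc, and let $h$ be a function on $SM$ with zero mean. Spread $G\,dl$ over $|t_1|,|t_2|\le d$ with a smooth bump. The resulting density has Hölder norm $O(d^{-3}\|G\|_{C^1})$. Since $g_t$ does not expand the added directions, the integral of $h\circ g_t$ changes by $O(d\,\|G\|_{C^1}\|h\|_{C^1})$. Using (F1) and optimizing $d$, we find $\alpha_1>0$ such that

$$\Big|\int G\,h(g_t\xi(l))\,dl\Big|\le Ce^{-\alpha_1t}\|G\|_{C^1}\|h\|_{C^1}.\tag{11}$$

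By (4), an admissible loop cannot close inside a small chart, so its length is bounded below. Use a partition of unity to cut it into arcs of length comparable to $\ell=\ell_0e^{-\alpha_1\eta s/3}$, and let $m_i$ be their $d\sigma$-measures. Then $\sum m_i\le C$. Since $\delta$ is bounded, the weight on the $i$-th arc has $C^1$ norm $O(m_i\ell^{-2})$.

We have $|\partial_wU_sQh|\le C(1+s)\|h\|_{C^1}$. Freezing $w$ on the $i$-th arc therefore costs $O((1+s)\ell m_i)\|h\|_{C^1}$. Applying (11) with $t=vs\ge\eta s$ and summing gives the bound

$$C\big[(1+s)\ell+\ell^{-2}e^{-\alpha_1\eta s}\big]\|h\|_{C^1}.$$

This proves the lemma with $\alpha=\alpha_1/3$. ∎

## 4. Application to the model

We write $\lesssim$ for an inequality that holds up to a factor $C\eta^{-n}$, where the integer $n$ does not depend on $\varepsilon$. Since $\eta=\gamma^\varepsilon$, such factors cost an arbitrarily small power of $\gamma$. Functions on $[0,E_T]$ are extended to $[0,E_T+1]$ by a fixed linear operator that is bounded in $C^4$.

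Introduce the widely separated times $T_j=\eta^{-2j}$ and the operators

$$G_j=\int_0^{T_j}U_sQ\,ds-\frac{\omega}{2\pi}\int_0^{2\pi/\omega}s\,U_s\Pi\,ds .$$

They satisfy $L_0G_j=-1+\bar\Pi+U_{T_j}Q$. We correct the observable $\varphi(E_o)$ to third order by setting

$$\varphi_0=\varphi(E_o),\qquad \varphi_j=G_jL_1\varphi_{j-1},\qquad \varphi^\gamma=\sum_{j=0}^3\gamma^j\varphi_j .$$

**Proposition 5.** Put $\nu=2$ for ensemble I and $\nu=1$ for ensemble II. For $0\le t\le\gamma^{-N}$,

$$|\mu_t(\varphi^\gamma)-\mu_t(\varphi)|\lesssim\gamma^\nu\|\varphi\|_{C^4},\tag{12}$$

$$\Big|\frac{d}{dt}\mu_t(\varphi^\gamma)-\gamma^2\mu_t(\mathcal A\varphi)\Big|\lesssim\gamma^{2+\nu}\|\varphi\|_{C^4}.\tag{13}$$

*Proof.* Let $\|\varphi\|_{C^4}=1$. Lemma 3 and (6) give the first of the bounds

$$\|\varphi_j\|_{4-j,6}\lesssim1,\qquad \|\varphi_j\|_{C^{4-j}}\lesssim e^{CT_j}.\tag{14}$$

The second follows from the elementary estimate $\|U_sh\|_{C^k}\le Ce^{Cs}\|h\|_{C^k}$.

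By construction,

$$L\varphi^\gamma=\sum_{j=1}^3\gamma^j\big(\bar\Pi+U_{T_j}Q\big)L_1\varphi_{j-1}+\gamma^4L_1\varphi_3.\tag{15}$$

Since $\eta T_j=T_{j-1}/\eta$, Lemma 4 and (14) give

$$|U_{T_j}QL_1\varphi_{j-1}|_1\lesssim\exp\big[(C-\alpha/\eta)T_{j-1}\big]=O(\gamma^\infty),$$

where $O(\gamma^\infty)$ means smaller than every power of $\gamma$. Also $|L_1\varphi_3|_6\lesssim1$.

The reflection $a\mapsto-a$ commutes with $G_j$ and reverses the sign of $L_1$. Hence $L_1\varphi_0$ and $L_1\varphi_2$ are odd in $a$, and $\bar\Pi$ annihilates them. Only $\gamma^2\bar\Pi L_1\varphi_1$ remains to be computed.

We have $L_1E_o=-p_zf$ and $L_1E_c=p_zf-L_0(zf)$. Both $L_0$ and $L_1$ preserve phase space volume, and both subsystems have constant densities of states. Integration by parts therefore gives

$$\bar\Pi L_1\varphi_1=(\partial_{E_o}-\partial_{E_c})\,\bar\Pi(-p_zf\varphi_1)+\partial_{E_c}\bar\Pi(zf\,L_0\varphi_1).\tag{16}$$

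Since $f$ has zero mean,

$$\varphi_1=-\varphi'(E_o)\int_0^{T_1}p_z(s)\,f\circ g_{vs}\,ds,$$

where $p_z(s)$ is the uncoupled solution. The phase average of $p_zp_z(s)$ is $E_o\cos\omega s$, so

$$\bar\Pi(-p_zf\varphi_1)=E_o\varphi'(E_o)\int_0^{T_1}\Gamma(vs)\cos\omega s\,ds .$$

Extending the integral to infinity gives $S(E_c)$, with an error that is $O(\gamma^\infty)$ together with its first derivative.

In the last term of (16) we use $L_0\varphi_1=p_zf\varphi'+U_{T_1}L_1\varphi_0$. The first summand contributes nothing, because $zp_z$ has zero phase average. The second contributes a multiple of $\Gamma(vT_1)$, which is again $O(\gamma^\infty)$ with its derivative. Altogether, by (7),

$$\Big|\frac d{dt}\mu_t(\varphi^\gamma)-\gamma^2\mu_t(\Psi)\Big|\lesssim\gamma^4,\qquad \Psi=(\partial_{E_o}-\partial_{E_c})\big[E_oS(E_c)\varphi'(E_o)\big].$$

On the energy surface $E_T-E_o=E_c+\gamma zf$, so

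$$\mathcal A\varphi(E_o)=\Psi+\gamma\,zf\,\partial_{E_c}\Psi+O(\gamma^2).$$

Together with (7) and (14), this proves (12) and (13) with $\nu=1$.

For $\nu=2$ we must show that $|\mu_t(h)|\lesssim\gamma$ in ensemble I, for $h=\varphi_1$ and for $h=zf\,\partial_{E_c}\Psi$. Both functions satisfy $\Pi h=0$, $\|h\|_{1,6}\lesssim1$ and $\|h\|_{C^1}\lesssim e^{CT_1}$. We use the exact response formula

$$\mu_t(h)=\mu_{t-T}(U_Th)+\gamma\int_0^T\mu_{t-s}(L_1U_sh)\,ds,\qquad T=\min(t,T_2).$$

The integral is $\lesssim1$ by (6), (7) and Lemma 3. If $t\le T_2$, the first term vanishes, because the bath starts out microcanonical. Otherwise it is $O(\gamma^\infty)$ by Lemma 4. ∎

## 5. Short time dynamics and energy diffusion

*Proof of Theorem 1(b).* Let $0\le t_1\le t_2\le\gamma^{-N}$ with $\gamma^2(t_2-t_1)\le\tau_0$, and put $\psi=P_{\gamma^2(t_2-t)}\varphi$. The map $\psi\mapsto\psi^\gamma$ is linear. Applying (13) to $\psi$, (12) to $\mathcal A\psi$, and then (F3), we obtain

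$$\Big|\frac d{dt}\mu_t(\psi^\gamma)\Big|\lesssim\gamma^{2+\nu}\|\varphi\|_{C^6}.$$

Integrating from $t_1$ to $t_2$ and using (12) at both ends gives

$$\big|\mu_{t_2}(\varphi)-\mu_{t_1}(P_{\gamma^2(t_2-t_1)}\varphi)\big|\lesssim\gamma^\nu\|\varphi\|_{C^6}.\tag{17}$$

The stated estimate is the case $t_1=0$, since $\varepsilon$ is arbitrary.

For optimality, take $\varphi(E)=E$. The equations of motion give $\frac{d^2}{dt^2}\mu_t(E_o)=\gamma^2\Gamma(0)\ne0$ at $t=0$. Thus the coefficient of $\gamma^2$ in the Taylor expansion of $\mu_t(E_o)$ is not linear in $t$. On the other hand, $P_{\gamma^2t}\varphi(E_0)=E_0+\gamma^2tD'(E_0)+O(\gamma^4t^2)$. At some fixed $t$ the difference is therefore not $o(\gamma^2)$. ∎

In particular, with $E_c=E_T-E_0$,

$$\mu_t(E_o)=E_0+\gamma^2t\,\big[S(E_c)-E_0S'(E_c)\big]+O(\gamma^{2-\varepsilon}+\gamma^4t^2).\tag{18}$$

The oscillator initially absorbs energy if $S(E_c)>E_0S'(E_c)$, and dissipates it if the inequality is reversed. This is the counterpart of the criterion in [4]. It involves no fitted correlation functions, and the error is controlled throughout $\gamma^{-\varepsilon}\ll t\ll\gamma^{-2}$.

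A zero of $S$ at a positive energy would block the diffusion. We now exclude such zeros.

*Proof of Theorem 1(a).* Suppose that $\hat\Gamma(k)=0$ for some $k>0$, and put $F_T=-\int_0^Te^{ikt}f\circ g_t\,dt$. In $L^2(SM)$,

$$\|F_T\|^2=2|T|\hat\Gamma(k)+O(1)=O(1),\qquad (X+ik)F_T=f-e^{ikT}f\circ g_T .$$

By mixing, every weak limit point as $T\to\pm\infty$ solves

$$(X+ik)F=f.\tag{19}$$

Mixing also excludes nonconstant eigenfunctions, so the solution $F$ is unique. The functions $\zeta^sF_T$ are uniformly bounded for $T>0$, and the functions $\zeta^uF_T$ are uniformly bounded for $T<0$. Since $X,\zeta^s,\zeta^u$ form a $C^1$ frame, $F$ belongs to the Sobolev space $H^1$.

Expand $F=\sum_nF_n$ with $VF_n=inF_n$. The operators $X_\pm=(X\mp iY)/2$ shift $n$ by $\pm1$. They satisfy $X_+^*=-X_-$ and $[X_+,X_-]=iKV/2$. Hence, for $n\ge0$,

$$\|X_+F_n\|^2-\|X_-F_n\|^2=-\frac n2\int K|F_n|^2d\xi\ \ge\ 2\kappa^2n\|F_n\|^2.\tag{20}$$

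For $n\ge1$, equation (19) reads

$$X_+F_{n-1}+X_-F_{n+1}=-ikF_n.\tag{21}$$

Put $j_n=\operatorname{Re}\langle X_+F_{n-1},iF_n\rangle$. Taking the real inner product of (21) with $X_-F_{n+1}-X_+F_{n-1}$ gives

$$\|X_-F_{n+1}\|^2-\|X_+F_{n-1}\|^2=-k(j_{n+1}-j_n).$$

By this identity and (20), the numbers $e_n=\|X_+F_{n-1}\|^2+\|X_-F_n\|^2+kj_n$ satisfy $e_{n+1}-e_n\ge2\kappa^2n\|F_n\|^2$. They tend to zero because $F\in H^1$. Therefore

$$-\tfrac14k^2\|F_n\|^2\le e_n\le-2\kappa^2n\|F_n\|^2,$$

where the lower bound comes from completing the square. It follows that $F_n=0$ for $n>k^2/(8\kappa^2)$.

Downward induction with (21) and (20) now gives $F_n=0$ for all $n\ge1$, and $X_+F_0=0$. The same argument applies to $\bar F$, with $k$ replaced by $-k$, and removes the negative modes. Thus $F$ is constant. Then $f=ikF$ is constant too, contrary to our assumptions. ∎

## 6. Long time behavior and thermal equilibrium

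*Proof of Theorem 2.* By uniform approximation we may take $\varphi$ smooth, and we may assume $\bar\varphi=0$. The function $\psi=P_\tau\varphi$ is uniformly bounded and has zero integral. Put $\mathcal I(\tau)=\int D\psi'^2dE$. Then

$$\frac d{d\tau}\int\psi^2dE=-2\mathcal I,\qquad \frac{d\mathcal I}{d\tau}=-2\int(\mathcal A\psi)^2dE\le0 .$$

Hence $\mathcal I\le C/\tau$, and the Cauchy–Schwarz inequality gives

$$|\psi(E_2)-\psi(E_1)|\le C\tau^{-1/2}\Big(\int_{E_1}^{E_2}\frac{dE}{D}\Big)^{1/2},\qquad 0<E_1<E_2<E_T.\tag{22}$$

By Theorem 1(a), $D>0$ inside the interval. Thus $\psi\to0$ locally uniformly, and so also in $L^2$.

Now fix $\tau_0$. For $t\le\tau_0\gamma^{-2}$, the second assertion follows from (17) with $t_1=0$. For larger $t\le\gamma^{-N}$, use (17) with $t_2=t$ and $t_1=t-\tau_0\gamma^{-2}$. Liouville's theorem gives $\mu_{t_1}\le Cm_\gamma$ at all times, with $C$ depending only on $\rho$. Therefore

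$$|\mu_t(\varphi)|+|\mu_0(P_{\gamma^2t}\varphi)|\le C\|P_{\tau_0}\varphi\|_{L^2}+o(1),$$

uniformly in such $t$. Let $\gamma\to0$ and then $\tau_0\to\infty$. ∎

Beyond polynomial times, trajectories may reach small values of $v$, where we have no control of the dynamics. The invariance of $m_\gamma$ nevertheless controls time averages.

*Proof of Theorem 3.* Let $\|\cdot\|$ be the norm of $L^2(m_\gamma)$. Splitting $[0,T']$ into blocks of length $T$ gives

$$\|h_{T'}\|\le\|h_T\|+\frac{T}{T'}\sup|h|,\qquad T\le T'\le\infty,\tag{23}$$

with the supremum taken over the energy surface.

Let $\varphi(E)$ be the average of $h$ over the set $\{E_o=E,\ E_c=E_T-E\}$, extended continuously beyond $E_T$. Write $h=\varphi(E_o)+\tilde h$. Since $m_\gamma(h)\to\bar\varphi$, we may assume $\bar\varphi=0$ and treat the two summands separately.

For fixed $T$, as $\gamma\to0$, the norm $\|\tilde h_T\|$ tends to the corresponding norm for the uncoupled flow. On each set $\{E_o=E,\ E_c=E_T-E\}$ with $0<E<E_T$, that flow is the product of a mixing flow and a rotation, and is therefore ergodic. The function $\tilde h$ has zero mean on each such set, so the limiting norm tends to zero as $T\to\infty$. By (23), $\|\tilde h_{T_\gamma}\|\to0$.

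For the other summand take $T=\tau\gamma^{-2}$. By invariance of $m_\gamma$,

$$\|\varphi(E_o)_T\|^2=\frac2\tau\int_0^\tau\Big(1-\frac s\tau\Big)\,m_\gamma\big(\varphi(E_o)\cdot\varphi(E_o)\circ\Phi_{s/\gamma^2}\big)\,ds .$$

Approximate the first factor in $L^1$ by a smooth function with compact support in $\{E_o<E_T\}$. Such a function is a linear combination of densities of type II. Theorem 2 then shows that the correlation tends to $E_T^{-1}\int\varphi\,P_s\varphi\,dE$ as $\gamma\to0$. This quantity tends to zero as $s\to\infty$.

Hence $\lim_{\gamma\to0}\|\varphi(E_o)_T\|$ is arbitrarily small for large $\tau$. Since $T/T_\gamma\to0$, inequality (23) completes the proof. ∎

Theorem 3 makes precise the suggestion in [4] that the coupled system is close to ergodic. It also supports the use of the volume entropy there. Both enclosed phase space volumes are linear in the energy, so the corresponding temperatures are $E_o$ and $E_c$, with $k_B=1$. Outside a set of initial conditions whose measure tends to zero, both have time averages close to $E_T/2$.

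The final approach to this value is slow, because a slow bath barely exchanges energy with the oscillator. This mechanism is the Jeans–Landau–Teller freezing known from molecular collisions [18].

*Proof of Theorem 4.* Let $\psi=P_\tau\varphi$ with $\varphi(E)=E-E_T/2$. By Theorems 1 and 2, $\mathcal E(\tau)-E_T/2=\psi(E_0)\to0$.

The derivative $\psi'$ satisfies

$$\partial_\tau\psi'=D(\psi')''+2D'(\psi')'+D''\psi'.$$

At the ends of the interval, $D(0)=0<D'(0)$ and $D(E_T)=D'(E_T)=0$. The maximum principle therefore gives $\psi'\ge0$ for all $\tau$.

We may assume $\varepsilon<1$. Choose a smooth function $0\le\chi\le1$ on $[0,\infty)$, supported in $[0,1]$ and equal to 1 near 0. Put $\chi_\ell(E)=\chi((E_T-E)/\ell)$. Since $D$ vanishes to infinite order at $E_T$, for every $n$ we have

$$\frac d{d\tau}\int\chi_\ell\,\psi\,dE=\int(\mathcal A\chi_\ell)\,\psi\,dE=O(\ell^n).$$

Initially the integral is at least $c\ell$, for small $\ell$. Given a large $\tau$, take $\ell=\tau^{-\varepsilon/2}$ and choose $n$ so that $\tau\ell^n=o(\ell)$. The monotonicity of $\psi$ and the fact that $\psi(E_0)\to0$ then give

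$$\int_{E_0}^{E_T}\big(\psi-\psi(E_0)\big)dE\ \ge\ \int\chi_\ell\,\big(\psi-\psi(E_0)\big)dE\ \ge\ \tfrac12c\ell .$$

On $[0,E_0]$ we have $D(E)\ge c'E$, so (22) gives $\int_0^{E_0}|\psi-\psi(E_0)|\,dE\le C\tau^{-1/2}$. Since $\int\psi\,dE=0$, we conclude that

$$E_T\,\psi(E_0)\le C\tau^{-1/2}-\tfrac12c\,\tau^{-\varepsilon/2}.$$

For large $\tau$ this implies $\psi(E_0)\le-\tau^{-\varepsilon}$. ∎

## 7. Conclusions

For the Hamiltonians (1), a single function $S$ determines both the initial energy flow and the relaxation that follows. The initial flow vanishes when $E_oS'(E_c)=S(E_c)$, whereas the equilibrium averages satisfy $\langle E_o\rangle=\langle E_c\rangle$. The two conditions need not agree, which gives an explanation, within this class of systems, for the kind of reversal observed in [4]. Indeed, by Theorem 4, a mean energy that starts above $E_T/2$ must cross that value and then return to it from below.

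Equal *a priori* probabilities need not be assumed for these systems. They follow from the equations of motion in the weak coupling limit, even when the infinite time average is taken first.

The results have limits. We do not prove ergodicity at fixed $\gamma$, and small stable islands may exist where the bath is nearly at rest. Theorems 2 and 3 come without rates. Theorem 2 requires a smooth initial density, and Theorem 4 concerns the limit $\gamma\to0$ taken first. Baths with a mixed phase space remain an open problem.
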